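\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{{\sf Q}}
\newcommand{\pa}{\partial}

\title{\Large\sf Classification of type II blowup speeds for the five dimensional energy critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every radial type II blowup solution of $u_t=\Delta u+|u|^{4/3}u$ in $\R^5$ satisfies $\|u(t)\|_\infty=(c+o(1))(T-t)^{-3k}$ for some $c>0$ and some integer $k\geq1$. No bound on the energy is assumed. Thus the list of speeds predicted by Filippas, Herrero and Vel\'azquez is complete in the radial class. We also show that it is not complete without radial symmetry, by constructing solutions with infinitely many new speeds. The first two are $(T-t)^{-20}$ and $(T-t)^{-27}|\log(T-t)|^{-3}$.
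\end{abstract}

\section{Introduction}
We study the possible speeds of blowup for the equation
\begin{equation}\label{eq}
u_t=\Delta u+|u|^{p-1}u\qquad\text{in }\R^n\times(0,T).
\end{equation}
By a solution we mean a classical solution which is bounded on $\R^n\times(0,T')$ for every $T'<T$. A solution which becomes unbounded as $t\to T$ is of type I when $(T-t)^{1/(p-1)}\|u(t)\|_\infty$ stays bounded, and of type II otherwise.

Below the Sobolev exponent $p_{\rm S}=\frac{n+2}{n-2}$ only type I occurs \cite{GK2,GMS}. Above the Joseph--Lundgren exponent, Herrero and Vel\'azquez \cite{HV2} found a discrete family of type II speeds, and Mizoguchi \cite{Miz} showed under additional assumptions that nonnegative radial solutions have no others. For the nonexistence of radial type II blowup between the two exponents, see Matano and Merle \cite{MM}.

For $p=p_{\rm S}$ and $3\leq n\leq6$, Filippas, Herrero and Vel\'azquez \cite{FHV} predicted sign changing type II solutions by matched asymptotics. For $n=5$ their list, with the exponent as corrected in \cite{Har5}, is
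\begin{equation}\label{list}
\|u(t)\|_\infty\sim(T-t)^{-3k}\qquad(k=1,2,3,\cdots).
\end{equation}
The speed $k=1$ was realized by del Pino, Musso and Wei \cite{dPMW}, and all speeds $k\geq2$ by Harada \cite{Har5}. Zhang and Zhao \cite{ZZ} combined different speeds at two points; see also \cite{WYZZ} for a boundary analogue. Constructions for $n=3,4,6$ are given in \cite{dPMWZZ,Sch,LSW,Har6}.

The converse question is whether anything else can happen. For $n\geq7$ there is no type II blowup near the ground states \cite{CMR} or for nonnegative solutions \cite{WW}. For radial solutions which remain bounded in $\dot H^1$, Aryan \cite{Ary} proved the soliton resolution. Such solutions are global if $n\geq7$ (K.~Kim and Merle \cite{KM}) or $n=6$ (Jeong and T.~Kim \cite{JK}). For $n=6$ the $\dot H^1$ bound cannot be dropped, because of the example in \cite{Har6}. For $n=3,4,5$, T.~Kim \cite{Kim} recently proved that a radial $\dot H^1$ bounded blowup solution carries exactly one bubble. The law for the scale of this bubble was left open there.

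In this paper we answer the question for $n=5$. Every radial type II solution has one of the speeds \eqref{list}, whether or not it is bounded in $\dot H^1$. On the other hand, there are nonradial one bubble solutions whose speeds are not in \eqref{list}.

\section{Main result}
From now on $n=5$ and $p=\frac73$. The ground states are
\[
\Q_\lambda(x)=\lambda^{-\frac32}\Q\Big(\frac x\lambda\Big),\qquad \Q(y)=\Big(1+\frac{|y|^2}{15}\Big)^{-\frac32}.
\]
Let $L^2_\rho$ and $H^1_\rho$ be the Lebesgue and Sobolev spaces on $\R^5$ with the weight $\rho(z)=e^{-|z|^2/4}$. Let $e_i(z)$ be the radial polynomial with $e_i(0)=1$ for which $(T-t)^ie_i(x/\sqrt{T-t})$ solves the heat equation.

\begin{thm}\label{Thm1}
Let $u$ be a radial solution of \eqref{eq} with a type II blowup at $t=T$. After replacing $u$ by $-u$ if necessary, there exist an integer $k\geq1$ and constants $A,\theta>0$ such that
\[
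u(x,t)=\Q_{\lambda(t)}(x)+v(x,t),
\]
where, as $t\to T$,
\[
\lambda(t)=A(T-t)^{2k}\big(1+O((T-t)^\theta)\big),\qquad \lambda(t)^{\frac32}\|v(t)\|_\infty\to0,
\]
\[
(T-t)^{1-k}v(z\sqrt{T-t},t)\to-\frac{105\pi}{64}k\sqrt A\,e_{k-1}(z)\qquad\text{in }H^1_\rho.
\]
In particular $(T-t)^{3k}\|u(t)\|_\infty\to A^{-3/2}$.
\end{thm}

\begin{thm}\label{Thm2}
For any integer $j\geq2$ and any $A>0$, there exist $T>0$ and a solution of \eqref{eq} with initial data in $H^1\cap L^\infty(\R^5)$ such that
\[
u(x,t)=\Q_{\lambda(t)}(x)+v(x,t),\qquad v\in L^\infty(\R^5\times(0,T)),
\]
where, as $t\to T$,
\[
\lambda(t)=(A+o(1))(T-t)^{\frac{14j}3+4}\times
\begin{cases}1&\text{if }3\nmid j,\\ |\log(T-t)|^2&\text{if }3\mid j.\end{cases}
\]
\end{thm}

\begin{rem}
The solutions in Theorem \ref{Thm2} have the same form as those of \cite{Har5}, but
\[
\|u(t)\|_\infty\sim
\begin{cases}(T-t)^{-(7j+6)}&\text{if }3\nmid j,\\ (T-t)^{-(7j+6)}|\log(T-t)|^{-3}&\text{if }3\mid j.\end{cases}
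\]
None of these speeds is in \eqref{list}. Hence radial symmetry cannot be removed from Theorem \ref{Thm1}. We do not claim that the two theorems exhaust the nonradial speeds.
\end{rem}

\begin{rem}
The main difficulty in Theorem \ref{Thm1} is to rule out that $v$ and $\lambda$ both vanish to infinite order at $t=T$. Unique continuation does not apply directly, since the bubble acts on $v$ as a source. We show that this source is superlinear in $v$, up to an arbitrarily short time delay. Then we use the frequency function of Poon \cite{Poon} on short time intervals (Lemma \ref{slow}). The speeds in Theorem \ref{Thm2} are produced by the nonlinearity acting on a caloric polynomial which vanishes at $x=0$ for all $t$.

Several tools come from earlier work. The matching with a caloric polynomial is from \cite{FHV,Har5}. The rescaling arguments in Section \ref{SecDec} are in the spirit of \cite{MM}. Proving inner estimates by compactness and a Liouville theorem is familiar from the gluing method \cite{DdPW}. For $\dot H^1$ bounded solutions the absence of a second bubble is due to \cite{Kim}, and Proposition \ref{one} ends with the same contradiction as his proof. The use of the smoothing effect in $L^2_\rho$ for the nonlinear term follows \cite{HV1}. Lemma \ref{nonzero} uses the Fourier proof of the injectivity of cosine type transforms (see \cite{Kol}).
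\end{rem}

\section{Preliminary}
We fix a smooth function $0\leq\chi\leq1$ on $\R$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. We write
\[
f(u)=|u|^{\frac43}u,\qquad \sigma=T-t,\qquad z=\frac x{\sqrt\sigma},\qquad\tau=-\log\sigma.
\]
A function is called even if it is invariant under $x\mapsto-x$. The notation $a\lesssim b$ means $a\leq Cb$. The exponent $\gamma$ always lies in $(0,\frac16]$, and constants may depend on it.

\subsection{Linearization around the ground state}
Put $V=f'(\Q)$, $H_y=\Delta_y+V$ and
\[
Z=\frac32\Q+y\cdot\nabla\Q=\frac32\Big(1-\frac{|y|^2}{15}\Big)\Big(1+\frac{|y|^2}{15}\Big)^{-\frac52}.
\]
A Beta integral gives $\|Z\|_2^2=\frac{21}{32}15^{5/2}\pi^3$.

We use the following standard facts (see for instance \cite{DM}). The positive spectrum of $H_y$ in $L^2(\R^5)$ consists of one simple eigenvalue $\mu_0$, whose eigenfunction $Y$ is radial and decays exponentially. The kernel is spanned by $Z$ and the $\pa_i\Q$, so its even part is spanned by $Z$. We fix a radial $\zeta\in C_c^\infty(B_1)$ with
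\[
(\zeta,Z)_2=1,\qquad(\zeta,Y)_2=0.
\]

\begin{lem}\label{Liou}
Let $b(s)$ be bounded, and let $\phi$ be an even continuous function solving
\[
\phi_s=H_y\phi+b(s)Z\qquad\text{in }\R^5\times(-\infty,s_0]
\]
in the sense of distributions. If $|\phi|\lesssim(1+|y|)^{-\gamma}$ and $(\phi(s),\zeta)_2=0$ for all $s$, then $\phi=ce^{\mu_0s}Y$ for a constant $c$.
\end{lem}

\begin{proof}
On each unit time interval $[s_1,s_1+1]$, the function $\phi-Z\int_{s_1}^sb$ solves the homogeneous equation. Hence $\psi=H_y\phi$ solves $\psi_s=H_y\psi$, and $|\psi|\lesssim(1+|y|)^{-\gamma}$ by interior estimates. The Duhamel formula from $s=-\infty$ gives
\[
\sup_s|\psi|\leq(-\Delta)^{-1}\big(V\sup_s|\psi|\big).
\]
Since $V\lesssim(1+|y|)^{-4}$, two applications give $|\psi|\lesssim(1+|y|)^{-3}$. So $\psi$ is an ancient solution which is bounded in $L^2$. By the spectral theorem, $\psi=c\mu_0e^{\mu_0s}Y+c'Z$.

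For fixed $s$, the function $\phi_*=\phi-ce^{\mu_0s}Y$ satisfies $H_y\phi_*=c'Z$. Testing with $Z\chi(|y|/R)$ gives $c'=O(R^{-\gamma})$, so $c'=0$. The preceding decay argument now shows that $\phi_*\in L^2$. Thus $\phi_*$ is a multiple of $Z$, and it vanishes because $(\phi_*,\zeta)_2=0$.
\end{proof}

\subsection{Local behavior of the heat equation}
In the variables $(z,\tau)$ we have $\sigma(\pa_t-\Delta_x)=\pa_\tau-A_z$, where $A_z=\Delta_z-\frac z2\cdot\nabla_z$. For a function of $(x,t)$, the norms $\|\cdot\|_\rho$, $\|\cdot\|_{H^1_\rho}$ and the inner product $(\cdot,\cdot)_\rho$ are always taken in the variable $z$.

On even functions, $-A_z$ is self-adjoint in $L^2_\rho$ with eigenvalues $i=0,1,2,\cdots$. The eigenfunctions for $i$ are polynomials of degree $2i$, and the radial ones are the multiples of $e_i$. The Mehler formula and the Schwarz inequality give $|e^{2A_z}\phi|\lesssim e^{|z|^2/32}\|\phi\|_\rho$. Therefore
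\begin{equation}\label{hyper}
\|f(e^{2A_z}\phi)\|_\rho\lesssim\|\phi\|_\rho^{\frac73}.
\end{equation}

\begin{lem}\label{heat}
Let $\phi$ be an even solution of $\phi_\tau=A_z\phi+F$ on $[\tau_0,\tau_1)$, with $\phi(\tau_0)\in H^1_\rho$ and $\|F\|_\rho$ locally bounded.

{\rm(i)} As long as $\phi\neq0$, the frequency $\mathcal N=\|\nabla\phi\|_\rho^2/\|\phi\|_\rho^2$ satisfies
\[
\Big|\frac d{d\tau}\log\|\phi\|_\rho+\mathcal N\Big|\leq\frac{\|F\|_\rho}{\|\phi\|_\rho},\qquad
\frac{d\mathcal N}{d\tau}\leq\frac{\|F\|_\rho^2}{2\|\phi\|_\rho^2}.
\]

{\rm(ii)} Let $\|F\|_\rho\leq Be^{-a\tau}$ with $a\notin\mathbb Z$, and let $\phi^\perp$ be the component of $\phi$ in the eigenspaces with $i>a$. Then
\[
\|\phi^\perp(\tau)\|_{H^1_\rho}\leq e^{-a(\tau-\tau_0)}\|\phi(\tau_0)\|_{H^1_\rho}+C_aBe^{-a\tau}.
\]
If moreover $\tau_1=\infty$ and $\phi$ is radial, then $\phi=\sum_{0\leq i<a}c_ie^{-i\tau}e_i+O(e^{-a\tau})$ in $H^1_\rho$ for some constants $c_i$.
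\end{lem}

\begin{proof}
Part (i) follows from the energy identity and from
\[
\|\phi\|_\rho^2\frac{d\mathcal N}{d\tau}=-2\|A_z\phi+\mathcal N\phi\|_\rho^2-2(F,A_z\phi+\mathcal N\phi)_\rho.
\]
On the eigenspaces with $i>a$, the norm of $e^{sA_z}:L^2_\rho\to H^1_\rho$ is at most $C(1+s^{-1/2})e^{-a's}$ for some $a'>a$. So the first assertion of (ii) follows from the Duhamel formula. For the second, integrate the equations of the remaining modes from $\tau=\infty$.
\end{proof}

\subsection{The Giga--Kohn estimates}
Let $u$ be a solution of \eqref{eq}. For $a\in\R^5$ and $T'\in(\frac T2,T]$, put
\[
W_{a,T'}(z,s)=(T'-t)^{\frac34}u(a+z\sqrt{T'-t},t),\qquad s=-\log(T'-t).
\]
We recall the weighted energy estimates of \cite{GK2}, which hold for every $p>1$ (see also \cite[Section 23]{QS}). For $t\geq\frac T4$, the function $W=W_{a,T'}$ satisfies
\begin{equation}\label{GK}
\|W(s)\|_\rho^2+\int_s^{s+1}\!\!\int\big(|\nabla W|^2+|W|^{\frac{10}3}\big)\rho\,dz\,ds'+\int_s^\infty\|W_s\|_\rho^2\,ds'\leq C,
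\end{equation}
where $C$ depends only on $T$ and $\|u(\frac T4)\|_{W^{1,\infty}}$. Taking $T'=t+R^2$, we get for $t\geq\frac T2$ and $R^2\leq T-t$
\begin{equation}\label{Morrey}
\int_{B_R(a)}u(x,t)^2dx+\int_t^{t+R^2/2}\!\!\int_{B_R(a)}|u|^{\frac{10}3}dx\,dt'\leq CR^2.
\end{equation}
Taking $(a,T')=(0,T)$, we get
\begin{equation}\label{diss}
\int_{T/2}^T\int\Big|u_t-\frac1{2\sigma}\Big(\frac32u+x\cdot\nabla u\Big)\Big|^2\rho(z)\,dx\,dt<\infty.
\end{equation}
We also use \cite[Theorem 1]{GK1}, which includes $p=p_{\rm S}$. It states that the only bounded solutions of
\begin{equation}\label{ss}
A_zW-\tfrac34W+f(W)=0\qquad\text{in }\R^5
\end{equation}
are $0$ and $\pm\kappa$, where $\kappa=(\frac34)^{3/4}$.

\section{Formal derivation of blowup speed}
This section is only motivation. Suppose that $u\approx\Q_\lambda+\Theta$, where $\Theta$ is regular on the scale $\sqrt\sigma\gg\lambda$. Projecting the equation on $Z(x/\lambda)$ as in \cite{FHV,Har5}, one finds
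\[
\frac d{dt}\sqrt\lambda\approx c_*\Theta(0,t),\qquad c_*=\frac{64}{105\pi}.
\]
A radial caloric function which vanishes to finite order begins with a multiple of $\sigma^{k-1}e_{k-1}(z)$. Since $e_{k-1}(0)\neq0$, this gives $\sqrt\lambda\sim\sigma^k$.

A nonradial caloric polynomial $P=\sigma^jP_*(z)$ can vanish identically on $x=0$. Then $\Theta(0,t)$ may be determined by the next term, which solves the heat equation with the source $f(P)$. This term has size $\sigma^\alpha$ with $\alpha=\frac{7j}3+1$, with an extra logarithm if $\alpha$ is an eigenvalue of $-A_z$. If it does not vanish at $x=0$, we get $\sqrt\lambda\sim\sigma^{\alpha+1}$ or $\sqrt\lambda\sim\sigma^{\alpha+1}|\log\sigma|$.

\section{Formulation}
\subsection{Setting}\label{SecSet}
We decompose an even solution as
\begin{equation}\label{dec}
u=\Q_{\lambda(t)}+v,\qquad\int v(\lambda y,t)\zeta(y)\,dy=0.
\end{equation}
Suppose that $\tilde\lambda^{3/2}u(\tilde\lambda\,\cdot,t)$ is close to $\Q$ in $L^\infty(B_2)$ for some $\tilde\lambda$. Since $(\zeta,Z)_2=1$, the implicit function theorem gives a unique $\lambda$ satisfying \eqref{dec} with $\lambda/\tilde\lambda$ close to $1$, and $\lambda$ is $C^1$ in $t$. We put
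\[
y=\frac x\lambda,\qquad\xi=\lambda(t)+|x|,\qquad\beta=\frac{\lambda'}{\sqrt\lambda},\qquad\epsilon=\frac\lambda{\sqrt\sigma},\qquad
{\sf a}(t)=\int v(\lambda y,t)Y(y)\,dy.
\]
With ${\sf N}(v)=f(\Q_\lambda+v)-f(\Q_\lambda)-f'(\Q_\lambda)v$, the equation for $v$ is
\begin{equation}\label{veq}
v_t=\Delta v+\lambda^{-2}\big(V(y)v+\beta Z(y)\big)+{\sf N}(v).
\end{equation}
Treating $|v|\leq\Q_\lambda$ and $|v|\geq\Q_\lambda$ separately, we see that
\begin{equation}\label{N}
|{\sf N}(v)-f(v)|\lesssim\Q_\lambda^{\frac13}v^2\lesssim\lambda^{\frac12}\xi^{-1}v^2.
\end{equation}
Hence
\begin{equation}\label{out}
v_t=\Delta v+f(v)+\mathcal R,\qquad
|\mathcal R|\lesssim\frac{\lambda^2|v|}{\xi^4}+\frac{\lambda|\beta|}{\xi^3}+\frac{\lambda^{\frac12}v^2}\xi.
\end{equation}
In the inner variable, $\phi(y,t)=v(\lambda y,t)$ solves
\begin{equation}\label{in}
\lambda^2\phi_t=H_y\phi+\beta Z+\lambda^{\frac32}\beta\,y\cdot\nabla_y\phi+\lambda^2{\sf N}(v).
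\end{equation}
We test \eqref{in} with $\zeta$ and move all derivatives onto $\zeta$. If $\lambda^{3/2}\|v\|_{L^\infty(B_\lambda)}$ is small, this gives
\begin{equation}\label{beta}
|\beta|\lesssim\|v\|_{L^\infty(B_\lambda)},\qquad|\lambda\lambda'|\lesssim\lambda^{\frac32}\|v\|_{L^\infty(B_\lambda)}.
\end{equation}

\subsection{Decomposition of a radial type II solution}\label{SecDec}
We first extract the innermost bubble and the next scale $L(t)$.

\begin{pro}\label{decomp}
Let $u$ be a radial type II solution. Then
\begin{equation}\label{apriori}
|u(x,t)|\lesssim|x|^{-\frac32}+\sigma^{-\frac34}.
\end{equation}
After a possible change of sign, $u$ has a decomposition \eqref{dec} for $t$ near $T$. There are a $C^1$ function $L(t)$ with $0<L\leq\sqrt\sigma$, $|LL'|\leq1$ and a function $U$ such that, for every $R>0$,
\begin{equation}\label{profile}
\frac\lambda L+\sup_{|x|\leq RL}\xi^{\frac32}\Big|v-L^{-\frac32}U\Big(\frac xL\Big)\Big|\to0\qquad\text{as }t\to T.
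\end{equation}
Here either $U=\pm\Q$, or $L=\sqrt\sigma$ and $U\in\{0,\pm\kappa\}$.
\end{pro}

\begin{proof}
{\it Step 1. Proof of \eqref{apriori}.}
Suppose that it fails. We apply the doubling lemma \cite[Lemma 5.1]{PQS} to $|u|^{2/3}$, using the parabolic distance to $\{x=0\}\cup\{t=T\}$. It gives points $(x_n,t_n)$ with $t_n\to T$ and
\[
r_n:=|u(x_n,t_n)|^{-\frac23}=o\big(\min\{|x_n|,\sqrt{T-t_n}\}\big)
\]
such that $r_n^{3/2}u(x_n+r_ny,t_n+r_n^2s)$ is uniformly bounded on sets exhausting $\R^5\times\R$. A subsequence converges locally uniformly to a function $\bar u$ with $|\bar u(0,0)|=1$. Since $u$ is radial and $|x_n|/r_n\to\infty$, the limit depends on only one space variable. Hence $\int_{B_R}\bar u(y,0)^2dy\gtrsim R^4$ for large $R$. This contradicts \eqref{Morrey}.

{\it Step 2. The self-similar scale.}
Let $\tau_n\to\infty$. By \eqref{apriori} and parabolic estimates, a subsequence of $W_{0,T}(z,\tau_n+s)$ converges in $C^{2,1}_{\rm loc}((\R^5\setminus\{0\})\times\R)$. By \eqref{GK} the limit is independent of $s$ and lies in $H^1_{\rm loc}(\R^5)$. So it is a weak solution of \eqref{ss} in all of $\R^5$. It is locally bounded by the Brezis--Kato theorem \cite{BK}, and hence bounded by \eqref{apriori}. Thus it equals $0$ or $\pm\kappa$. By continuity in $\tau$, $W_{0,T}(\tau)$ converges in $C^2_{\rm loc}(\R^5\setminus\{0\})$ to a single constant $W_\infty\in\{0,\pm\kappa\}$.

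{\it Step 3. Smaller scales.}
Let $t_n\to T$ and $r_n=o(\sqrt{T-t_n})$. By \eqref{apriori}, a subsequence of $r_n^{3/2}u(r_ny,t_n+r_n^2s)$ converges in $C^{2,1}_{\rm loc}((\R^5\setminus\{0\})\times\R)$. The integral $\iint u_t^2$ is scale invariant and $r_n^2/(T-t_n)\to0$, so \eqref{diss} shows that the limit $\bar u$ is stationary. By \eqref{Morrey}, $\bar u\in L^{10/3}(\R^5)$.

As a function of $\log r$, $q=r^{3/2}\bar u(r)$ lies in $L^{10/3}(\R)$ and solves $q''=\frac94q-f(q)$. Apart from $0$ and the two homoclinic orbits, all orbits of this equation are periodic or nonzero constants. Therefore $\bar u=0$ or $\bar u=\pm\Q_\mu$ for some $\mu>0$.

{\it Step 4. Counting the bubbles.}
Put $q_*=\frac12\max_rr^{3/2}\Q(r)$. The equation $r^{3/2}\Q=q_*$ has two roots $c_1<c_2$, both simple. Fix $\nu_0>0$ with $\kappa\nu_0^{3/2}<q_*$, and define
\[
\Sigma(t)=\{r\in(0,\nu_0\sqrt\sigma]:\ r^{\frac32}|u(r,t)|=q_*\}.
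\]
If $r_n\in\Sigma(t_n)$ and $t_n\to T$, then $r_n=o(\sqrt{T-t_n})$ by Step 2, and the limit in Step 3 is nonzero. Hence for $t\geq t_0$, with $t_0$ near $T$, all points of $\Sigma(t)$ are simple roots and stay away from $\nu_0\sqrt\sigma$. On compact time intervals they also stay away from $0$. By the implicit function theorem,
\[
\Sigma(t)=\{R_1(t)<\cdots<R_{2N}(t)\}
\]
with $N\geq0$ independent of $t$ and $R_i\in C^1$. Since the limits in Step 3 are stationary, $R_iR_i'\to0$.

Put $\lambda_i=R_{2i-1}/c_1$. The function $r^{3/2}|u|$ is increasing at $R_{2i-1}$, so Step 3 gives
\begin{equation}\label{bubble}
\lambda_i^{\frac32}u(\lambda_iy,t)\to\pm\Q\qquad\text{in }C^2_{\rm loc}(\R^5\setminus\{0\}).
\end{equation}
The sign is independent of $t$ by continuity. Since $r^{3/2}\Q=q_*$ has only two roots and they are simple, $\lambda_i/\lambda_{i+1}\to0$.

{\it Step 5. The core.}
Put $l(t)=\lambda_1(t)$ if $N\geq1$, and $l(t)=\sqrt\sigma$ if $N=0$. We claim that $h(t)=l^{3/2}\|u(t)\|_\infty$ is bounded. If not, take $t_n\to T$ with $h(t_n)=\max_{[t_0,t_n]}h\to\infty$, and put $r_n=\|u(t_n)\|_\infty^{-2/3}=o(l(t_n))$. Since $ll'$ is bounded, the rescaled solutions of Step 3 are uniformly bounded for $-1\leq s\leq0$. At $s=0$ their modulus attains the value $1$ in a fixed ball, by \eqref{apriori}. So the limit is nonzero, and $\Sigma(t_n)$ contains a point comparable to $r_n$. This is impossible, and the claim follows.

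As the blowup is of type II, we conclude that $N\geq1$. The claim also shows that \eqref{bubble} with $i=1$ holds locally uniformly in $\R^5$. We may assume that its sign is positive. Then \eqref{dec} holds with $\lambda/\lambda_1\to1$.

If $N\geq2$, take $L=\lambda_2$ and let $U$ be the limit in \eqref{bubble} for $i=2$. If $N=1$, take $L=\sqrt\sigma$ and $U=W_\infty$. It suffices to check \eqref{profile} along sequences $(x_n,t_n)$ of three kinds. If $|x_n|\lesssim\lambda$, it follows from the convergence in the core. If $|x_n|\sim L$, it follows from \eqref{bubble} or Step 2. If $\lambda\ll|x_n|\ll L$, no point of $\Sigma(t_n)$ is comparable to $|x_n|$, so the limit in Step 3 with $r_n=|x_n|$ is zero.
\end{proof}

\section{Inner solution}
In Sections \ref{SecPt} and \ref{SecMod}, $u$ is any even solution with a decomposition \eqref{dec}. The results are used for both theorems.

\subsection{Pointwise estimate for $v(x,t)$}\label{SecPt}
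\begin{pro}\label{inner}
There exist $\eta>0$ and $C_0>1$, depending only on $\gamma$, with the following properties.

{\rm(i)} Let $0<l\leq r$. If $\lambda\leq r$ and $|v|\leq\eta\xi^{-3/2}$ on $\bar B_{2r}\times[t_0-l^2,t_0+l^2]$, then at $t=t_0$
\[
\sup_{B_r}\xi^\gamma|v|+\lambda^\gamma|\beta|\leq C_0r^\gamma l^{-\frac52}\sup_{|t-t_0|\leq l^2}\|v(t)\|_{L^2(B_{2r})}.
\]

{\rm(ii)} Let $t_1<T$. Suppose that on $\R^5\times[0,t_1]$ the function $\xi^\gamma v$ is bounded and continuous, $\lambda^2\leq T$ and $|v|\leq\eta(\xi^{-3/2}+T^{-3/4})$. Then
\[
\sup_{\R^5\times[0,t_1]}\xi^\gamma|v|\leq C_0\Big(\sup_{\R^5\times\{0\}}\xi^\gamma|v|+\sup_{[0,t_1]}\lambda^\gamma|{\sf a}|\Big).
\]
\end{pro}

\begin{proof}
In each case we take a sequence of counterexamples with $\eta\to0$ and $C_0\to\infty$. We omit the index and pass to subsequences freely. By \eqref{beta}, $|\lambda\lambda'|\lesssim\eta$. Hence
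\begin{equation}\label{Lip}
|\lambda(t)-\lambda(t')|\lesssim\sqrt{\eta|t-t'|}.
\end{equation}

(i) The function $d(x,t)=\min\{2r-|x|,(l^2-|t-t_0|)^{1/2}\}$ is $1$-Lipschitz for the parabolic distance. It equals $d(0,t)=\max_xd(x,t)$ on $B_r$. Let $M=\max d^{5/2}\xi^\gamma|v|$ be attained at $(\bar x,\bar t)$, and let $\bar d,\bar\xi$ be the values of $d,\xi$ there. By \eqref{beta},
\[
|\beta|\lesssim Md(0,t)^{-\frac52}\lambda^{-\gamma}.
\]
So the failure of (i) implies
\begin{equation}\label{contra}
r^\gamma\sup_t\|v(t)\|_{L^2(B_{2r})}=o(M).
\end{equation}
By \eqref{N}, $|{\sf N}(v)|\lesssim\eta\xi^{-2}|v|$. Therefore \eqref{veq} gives
\begin{equation}\label{rhs}
|v_t-\Delta v|\lesssim Md^{-\frac52}\xi^{-2-\gamma}\big((\lambda/\xi)^{1-\gamma}+\eta\big).
\end{equation}

Suppose first that $\bar d\lesssim\bar\xi$. On a parabolic cylinder of radius $c\bar d$ around $(\bar x,\bar t)$ we have $d\sim\bar d$ and $\xi\sim\bar\xi$. By \eqref{rhs} and the interior gradient estimate, $|v(\cdot,\bar t)|\geq\frac12M\bar d^{-5/2}\bar\xi^{-\gamma}$ on a ball of radius $c'\bar d$. Since $\bar\xi\leq3r$, this contradicts \eqref{contra}.

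Thus $\bar d/\bar\xi\to\infty$. We consider the functions
\[
M^{-1}\bar d^{\frac52}\bar\xi^\gamma\,v(\bar\xi y,\bar t+\bar\xi^2s).
\]
By \eqref{Lip}, $\lambda(\bar t+\bar\xi^2s)/\bar\xi$ converges locally uniformly to a constant $\bar\lambda\in[0,1]$. By \eqref{rhs}, the rescaled functions converge locally uniformly on $\{\bar\lambda+|y|>0\}\times\R$. The limit $\phi$ satisfies $|\phi|\leq(\bar\lambda+|y|)^{-\gamma}$, with equality at one point.

If $\bar\lambda=0$, then $\phi$ solves the heat equation for $y\neq0$, by \eqref{rhs}. The singularity is removable since $\gamma<3$. Hence $|\phi(s)|\leq e^{S\Delta}|y|^{-\gamma}\lesssim S^{-\gamma/2}$ for all $S>0$, and $\phi=0$.

If $\bar\lambda>0$, the rescaled $\beta$ has a bounded weak-$*$ limit. After a dilation, $\phi$ satisfies the assumptions of Lemma \ref{Liou} for every $s_0$. Since $\phi$ is bounded as $s\to\infty$, again $\phi=0$. Both cases give a contradiction.

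(ii) Let $M$ be the left-hand side. By assumption, both terms in the bracket are $o(M)$. Now $|{\sf N}(v)|\lesssim\eta(\xi^{-2}+T^{-1})|v|$. So \eqref{rhs} holds with $d=1$ and with the additional term $M\eta T^{-1}\xi^{-\gamma}$.

Let $(x,t)$ satisfy $t\leq\xi^2$, where $\xi=\xi(x,t)$. On $B_{\xi/4}(x)\times[0,t]$ the weight is comparable to $\xi$, by \eqref{Lip}. We compare $\pm v(x',t')$ there with
\[
CM\xi^{-\gamma}\Big(o(1)+\frac{|x'-x|^2+11t'}{\xi^2}+\frac{\eta t'}T\Big).
\]
This gives
\begin{equation}\label{layer}
\xi^\gamma|v(x,t)|\lesssim M\big(o(1)+t\xi^{-2}\big).
\end{equation}

Take $(\bar x,\bar t)$ with $\bar\xi^\gamma|v(\bar x,\bar t)|\geq M/2$. By \eqref{layer}, $\bar\xi^2\lesssim\bar t\leq T$. We rescale as in (i), with $\bar d=1$. The limit $\phi\neq0$ solves the same equation as in (i) for $-S<s\leq0$, where $S=\lim\bar t/\bar\xi^2\in(0,\infty]$.

If $S<\infty$, then $\phi$ has zero initial data by \eqref{layer}. The Duhamel formula gives $\phi=0$; when $\bar\lambda>0$ we also use the Gronwall inequality and the bound $|b(s)|\lesssim\|\phi(s)\|_\infty$ from \eqref{beta}. If $S=\infty$ and $\bar\lambda=0$, then $\phi=0$ as in (i). If $S=\infty$ and $\bar\lambda>0$, Lemma \ref{Liou} gives $\phi=ce^{\mu_0s}Y$ after a dilation, and $c=0$ because $\lambda^\gamma{\sf a}=o(M)$. This contradiction completes the proof.
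\end{proof}

\subsection{Equation for $\lambda(t)$}\label{SecMod}
Let $r(t)$ be a positive $C^1$ function with $|rr'|\leq1$. Put
\[
\Gamma(x,t)=\frac{\chi(|x|/r)}{8\pi^2|x|^3},\qquad(\pa_t+\Delta)\Gamma=K-\delta_{x=0}.
\]
The function $K$ is supported in $r\leq|x|\leq2r$, and it satisfies $|K|\lesssim r^{-5}$ and $\int K\,dx=1+O(|rr'|)$. Recall that $c_*=\frac{64}{105\pi}$.

\begin{lem}\label{mod}
Suppose that $\lambda\leq r$ and that, for some function $m(t)\leq r^{-3/2}$,
\begin{equation}\label{m}
\sup_{B_{2r}}\xi^\gamma|v|+\lambda^\gamma|\beta|\leq mr^\gamma.
\end{equation}
Then there is a $C^1$ function $\mathcal E(t)$ with $|\mathcal E|\lesssim mr^2(\lambda/r)^{1/2}$ such that
\[
\frac d{dt}\Big(\frac{\sqrt\lambda}{c_*}+\int v\Gamma\,dx+\mathcal E\Big)=\int vK\,dx+\int f(v)\Gamma\,dx+O\big(m(\lambda/r)^{\frac12}\big).
\]
\end{lem}

\begin{proof}
With $c_Z=12\pi^215^{3/2}$, we define
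\[
\Gamma_\lambda=-\frac{Z(x/\lambda)}{c_Z\lambda^3}\chi\Big(\frac{|x|}r\Big)=\frac{|x|^2-15\lambda^2}{8\pi^2(|x|^2+15\lambda^2)^{\frac52}}\chi\Big(\frac{|x|}r\Big),\qquad
\mathcal E=\int v(\Gamma_\lambda-\Gamma)\,dx.
\]
By scaling we may assume that $r=1$ at the time considered, so that $m\leq1$. The explicit formula and $H_yZ=0$ give, on $B_2$,
\[
|\Gamma_\lambda-\Gamma|\lesssim\frac{\lambda^2}{\xi^2|x|^3},\qquad
|(\pa_t+\Delta+\lambda^{-2}V)\Gamma_\lambda-K|\lesssim\lambda^2+\frac{\lambda^{\frac32}|\beta|}{\xi^5}.
\]
In particular $|\mathcal E|\lesssim m\lambda^{2-\gamma}$. From \eqref{veq},
\[
\frac d{dt}\int v\Gamma_\lambda=\int v(\pa_t+\Delta+\lambda^{-2}V)\Gamma_\lambda+\int{\sf N}(v)\Gamma_\lambda-\frac\beta{c_Z}\big(\|Z\|_2^2+O(\lambda)\big).
\]
By \eqref{m} and \eqref{N}, the three terms on the right equal respectively
\[
\int vK+O(m\lambda^2+m^2\lambda^{\frac32-2\gamma}),\qquad
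\int f(v)\Gamma+O(m^2\lambda^{\frac12}+m^{\frac73}\lambda^{2-\frac73\gamma}),
\]
\[
-\frac{2\|Z\|_2^2}{c_Z}\frac d{dt}\sqrt\lambda+O(m\lambda^{1-\gamma}).
\]
All the errors are $O(m\lambda^{1/2})$, and $2\|Z\|_2^2/c_Z=1/c_*$.
\end{proof}

We record the case $r=\sqrt\sigma$. Let $\Theta$ be a $C^{2,1}$ function such that $\Theta(0,t)$ is integrable up to $T$. Put
\begin{equation}\label{D}
w=v-\Theta,\qquad D(t)=\frac{\sqrt\lambda}{c_*}+\int_t^T\Theta(0,t')\,dt'+\int w\Gamma\,dx+\mathcal E.
\end{equation}
We have
\[
\frac d{dt}\int\Theta\Gamma=\int\Theta K-\Theta(0,t)+\int(\Theta_t-\Delta\Theta)\Gamma.
\]
Also $\int|w|\Gamma\,dx\lesssim\sigma\|w\|_{H^1_\rho}$, by the Sobolev inequality and $|z|^{-3}\in L^{10/7}(B_2)$. Under the assumptions of Lemma \ref{mod} we therefore get
\begin{gather}
\Big|D-\frac{\sqrt\lambda}{c_*}-\int_t^T\Theta(0,t')\,dt'\Big|\lesssim\sigma\big(\|w\|_{H^1_\rho}+m\epsilon^{\frac12}\big),\label{D1}\\
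|D'|\lesssim\|w\|_\rho+m\epsilon^{\frac12}+\int|f(v)-\Theta_t+\Delta\Theta|\,\Gamma\,dx.\label{D2}
\end{gather}

\subsection{Vanishing of the next profile}
\begin{pro}\label{one}
In Proposition \ref{decomp} we have $U=0$ and $L=\sqrt\sigma$.
\end{pro}

\begin{proof}
Otherwise $U(0)\neq0$. By \eqref{profile} and $|LL'|\leq1$, Proposition \ref{inner} (i) applies for $t_0$ near $T$ with $l=r=\nu_1L(t_0)$, where $\nu_1$ is a small fixed constant. Since $|v|\lesssim|x|^{-3/2}$ on the cylinder, we get
\[
\xi^\gamma|v|+\lambda^\gamma|\beta|\lesssim L^{\gamma-\frac32}\qquad\text{for }|x|\leq\nu_1L.
\]
So for small $\nu$ we can use Lemma \ref{mod} with $r=\nu L$ and $m=C\nu^{-\gamma}L^{-3/2}$. Let $\Xi(t)$ be the quantity differentiated there. With constants independent of $\nu$, we have
\[
\int|v|\Gamma+|\mathcal E|\lesssim mr^2\lesssim\nu L^{\frac12},\qquad\int|f(v)|\Gamma\lesssim m^{\frac73}r^2\lesssim\nu L^{-\frac32}.
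\]
We evaluate $\int vK$ by \eqref{profile}, and obtain
\[
|\Xi|\leq(C\nu+o(1))L^{\frac12},\qquad\Xi'=\big(U(0)+O(\nu)+o(1)\big)L^{-\frac32}.
\]
Recall that $L\leq\sqrt\sigma$. The first relation gives $|\Xi|\leq(C\nu+o(1))\sigma^{1/4}$. Integrating the second from $t$ to $T$ gives $|\Xi|\geq2|U(0)|\sigma^{1/4}$ for small $\nu$ and $t$ near $T$. These bounds are incompatible if $\nu$ is small.
\end{proof}

\section{Outer solution}
In this section $u$ is a radial type II solution, $\gamma=\frac16$, and $\tau$ is large. We put
\[
\psi(z,\tau)=\sigma^{\frac34}v(x,t),\qquad I(\tau)=\|\psi(\tau)\|_\rho,\qquad J(\tau)=\sup_{\tau'\geq\tau}I(\tau').
\]
By Propositions \ref{decomp} and \ref{one}, for every $R$,
\begin{equation}\label{small}
\epsilon+\sup_{|z|\leq R}(\epsilon+|z|)^{\frac32}|\psi|\to0,\qquad\sup_{|z|\geq1}|\psi|\lesssim1.
\end{equation}
In particular $J\to0$. We write \eqref{out} as
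\begin{equation}\label{psi}
\psi_\tau=A_z\psi+q\psi+F,
\end{equation}
where
\[
q=-\tfrac34+|\psi|^{\frac43}{\bf1}_{|z|>1},\qquad F=\sigma^{\frac74}\mathcal R+f(\psi){\bf1}_{|z|\leq1}.
\]
By \eqref{small} there is $M\geq1$ such that $|q|\leq M$.

\subsection{Estimate of $F$}
\begin{lem}\label{source}
For $0<\delta\leq1$ put $J_\delta(\tau)=\delta^{-5/4}J(\tau-\delta)$. There is $\tau_*$ such that, for $\tau\geq\tau_*$ and uniformly in $\delta$,
\begin{gather}
\sup_{|z|\leq2}(\epsilon+|z|)^\gamma|\psi|+\epsilon^\gamma\sigma^{\frac34}|\beta|\lesssim J_\delta,\label{S1}\\
\epsilon^{\frac23}\lesssim J_\delta,\label{S2}\\
\|F\|_\rho\lesssim J_\delta^{\frac32}\qquad\text{if }J_\delta\leq1.\label{S3}
\end{gather}
In particular $J(\tau)>0$ for all $\tau$.
\end{lem}

\begin{proof}
By \eqref{small}, Proposition \ref{inner} (i) applies with $r=2\sqrt\sigma$ and $l^2=\delta\sigma/2$. This gives \eqref{S1}. Hence $|(\lambda^{2/3})'|\lesssim\sigma^{-2/3}J_\delta$. Since $J_\delta$ is nonincreasing and $\lambda\to0$, integration up to $T$ gives \eqref{S2}.

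By \eqref{out},
\begin{equation}\label{Rz}
\sigma^{\frac74}|\mathcal R|\lesssim\frac{\epsilon^2|\psi|}{(\epsilon+|z|)^4}+\frac{\epsilon\sigma^{\frac34}|\beta|}{(\epsilon+|z|)^3}+\frac{\epsilon^{\frac12}\psi^2}{\epsilon+|z|}.
\end{equation}
We use \eqref{S1} for $\beta$ and for $\psi$ in $|z|\leq1$. In $|z|\geq1$ we use $|\psi|\lesssim1$ and $I\leq J_\delta$. For $J_\delta\leq1$ this yields
\[
\|F\|_\rho\lesssim\epsilon^{\frac12-\gamma}J_\delta+J_\delta^{\frac73}.
\]
Since $\frac12-\gamma=\frac13$, \eqref{S3} follows from \eqref{S2}.
\end{proof}

\subsection{Lower bound for $\psi(z,\tau)$}
\begin{lem}\label{slow}
For large $\tau$ we have $J(\tau-3)\leq J(\tau)^{5/6}$.
\end{lem}

\begin{proof}
For large integers $i$, let $\tau_i$ be the last time at which $I=e^{-i^2}$. Then $J(\tau_i)=e^{-i^2}$ and $\tau_i$ is increasing. Since $J>0$, we have $\tau_i\to\infty$. We claim that for large $i$, and for any $h$ with $i^{-2}\leq h\leq(10M^2)^{-1}$,
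\begin{equation}\label{ind}
\tau_{i+1}-\tau_i\geq h\quad\Longrightarrow\quad\tau_{i+2}-\tau_{i+1}\geq h.
\end{equation}

Put $\delta=e^{-i}$ and $\tau'=\tau_{i+1}-h+\delta\geq\tau_i+\delta$. By \eqref{S3}, $\|F\|_\rho\lesssim e^{2i-3i^2/2}$ for $\tau\geq\tau'$. Let $\phi$ solve
\[
\phi_\tau=A_z\phi+q\phi,\qquad\phi(\tau')=\psi(\tau').
\]
For large $i$, the energy estimate gives
\begin{equation}\label{close}
\|\phi-\psi\|_\rho\leq e^{-i}e^{-(i+2)^2}\qquad\text{on }[\tau',\tau'+1].
\end{equation}
Thus $\|\phi(\tau')\|_\rho\leq e^{-i^2}$ and $\|\phi(\tau_{i+1})\|_\rho\geq(1-e^{-i})e^{-(i+1)^2}$. By Lemma \ref{heat} (i), at some time in $[\tau',\tau_{i+1}]$ the frequency of $\phi$ satisfies
\[
\mathcal N\leq\frac{2i+1+2e^{-i}}{h-\delta}+M\leq\frac{2i+\frac32}h+M.
\]
The second inequality uses $h\geq i^{-2}$. By the same lemma, $\phi$ does not vanish up to $\tau_{i+1}+h$, and $\mathcal N$ increases by at most $M^2h$ until then. Consequently $\log\|\phi\|_\rho$ decreases on $[\tau_{i+1},\tau_{i+1}+h]$ by at most
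\[
2i+\tfrac32+2Mh+M^2h^2\leq2i+2.
\]
Together with \eqref{close}, this gives
\[
I(\tau_{i+1}+h)\geq\big(e(1-e^{-i})-e^{-i}\big)e^{-(i+2)^2}>e^{-(i+2)^2}.
\]
This proves \eqref{ind}.

Since $\tau_i\to\infty$ and $\sum i^{-2}<\infty$, there are arbitrarily large $i_0$ with $\tau_{i_0+1}-\tau_{i_0}\geq i_0^{-2}$. Fix one and take $h=i_0^{-2}$. By \eqref{ind}, $\tau_{i+1}-\tau_i\geq h$ for all $i\geq i_0$. It follows that, for large $\tau$,
\[
\sqrt{-\log J(\tau)}\leq\sqrt{-\log J(\tau-3)}+\frac3h+2.
\]
Since $J\to0$, the lemma follows.
\end{proof}

\begin{pro}\label{lead}
There exist an integer $k\geq1$ and constants $c\neq0$, $\theta>0$ such that
\[
\|v-c\,\sigma^{k-1}e_{k-1}\|_{H^1_\rho}\lesssim\sigma^{k-1+\theta}.
\]
\end{pro}

\begin{proof}
Write $\psi_\tau=A_z\psi-\frac34\psi+G$, where $G=F+f(\psi){\bf1}_{|z|>1}$. On $\{|z|\geq1\}\times[\tau-2,\tau]$, the estimates \eqref{S1} with $\delta=1$ and \eqref{Rz} give
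\[
|\psi_\tau-A_z\psi|\lesssim|\psi|+J(\tau-3).
\]
They also give $|\psi|\lesssim J(\tau-3)$ on $|z|=1$. By the maximum principle,
\[
|\psi(\tau)|\lesssim e^{2A_z}|\psi(\tau-2)|+J(\tau-3)\qquad\text{for }|z|\geq1.
\]
From \eqref{hyper}, \eqref{S3} and Lemma \ref{slow}, we obtain
\[
\|G(\tau)\|_\rho\lesssim J(\tau-3)^{\frac32}\leq J(\tau)^{\frac54}.
\]
Hence $\frac12(I^2)'\leq-\frac34I^2+CIJ^{5/4}$.

If $I(\tau)<J(\tau)$ for some large $\tau$, then $I$ has an interior maximum on $[\tau,\infty)$. At this point $I=J>0$ and $(I^2)'=0$, which contradicts the last inequality. Therefore, for large $\tau$,
\[
I=J,\qquad\|G\|_\rho\lesssim I^{\frac54},\qquad I\lesssim e^{-\frac\tau2}.
\]
We apply Lemma \ref{heat} (i) to $v=e^{3\tau/4}\psi$. The derivative of its frequency is at most $CI^{1/2}$, which is integrable. So the frequency is bounded, and $I\gtrsim e^{-C\tau}$.

Thus $a_*=\sup\{a:I=O(e^{-a\tau})\}$ lies in $[\frac12,\infty)$. Choose $a\in(a_*,\frac54a_*)$ with $a-\frac34\notin\mathbb Z$. Then $\|G\|_\rho\lesssim e^{-a\tau}$, and Lemma \ref{heat} (ii) gives
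\[
v=\sum_{0\leq i<a-\frac34}c_i\sigma^ie_i+O(\sigma^{a-\frac34})\qquad\text{in }H^1_\rho.
\]
Since $a>a_*$, some $c_i$ is nonzero. We let $k-1$ be the first such index.
\end{proof}

\section{Proof of Theorem \ref{Thm1}}
Let $\Theta=c\,\sigma^{k-1}e_{k-1}(z)$ be given by Proposition \ref{lead}. Then $J\lesssim\sigma^{k-1/4}$. By \eqref{S1}, the condition \eqref{m} holds with $r=\sqrt\sigma$ and $m=C\sigma^{k-1}$. By \eqref{S2}, $\epsilon$ is bounded by a positive power of $\sigma$. Moreover $\Theta_t=\Delta\Theta$ and
\[
\int|f(v)|\Gamma\,dx\lesssim\sigma m^{\frac73}\lesssim\sigma^k.
\]
After decreasing $\theta$, \eqref{D2} gives $|D'|\lesssim\sigma^{k-1+\theta}$. By \eqref{D1}, $D\to0$ as $t\to T$, so $|D|\lesssim\sigma^{k+\theta}$. Using \eqref{D1} again, we get
\[
\sqrt{\lambda(t)}=-\frac{c_*c}k\sigma^k+O(\sigma^{k+\theta}).
\]
Since $c\neq0$, this forces $c<0$. We put $A=(c_*c/k)^2$, that is, $c=-\frac{105\pi}{64}k\sqrt A$. Finally $\lambda^{3/2}\|v\|_\infty=\epsilon^{3/2}\|\psi\|_\infty\to0$ by \eqref{small}. This proves Theorem \ref{Thm1}.\qed

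\section{Proof of Theorem \ref{Thm2}}
We fix $j\geq2$ and put $\alpha=\frac{7j}3+1$.

\subsection{Choice of $\Theta(x,t)$}
Let $\mathcal V$ be the space of polynomials
\[
P_*(z)=S_{2j}(z)+(|z|^2-8j-2)S_{2j-2}(z),
\]
where $S_l$ is any real homogeneous harmonic polynomial of degree $l$. We have $\Delta(|x|^2S_{2j-2})=(8j+2)S_{2j-2}$. Hence $P(x,t)=\sigma^jP_*(z)$ is an even caloric polynomial, and $P(0,t)=0$ because $j\geq2$.

Let $\Pi$ be the orthogonal projection onto $\ker(A_z+\alpha)$. It is zero unless $3\mid j$. We define
\[
G_*=(-A_z-\alpha)^{-1}(1-\Pi)f(P_*),\qquad
\Theta=P+\sigma^\alpha\big(\tau\,\Pi f(P_*)+G_*\big)(z).
\]
Then $G_*\in H^1_\rho\cap C^2(\R^5)$ and
\begin{equation}\label{Theta}
\Theta_t-\Delta\Theta=f(P).
\end{equation}
The leading coefficient of $\Theta(0,t)$ is $\mathcal L(f(P_*))$, where
\[
\mathcal L(F)=\begin{cases}\big((-A_z-\alpha)^{-1}F\big)(0)&\text{if }3\nmid j,\\(\Pi F)(0)&\text{if }3\mid j.\end{cases}
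\]

\begin{lem}\label{nonzero}
There exists $P_*\in\mathcal V$ such that $\mathcal L(f(P_*))\neq0$.
\end{lem}

\begin{proof}
By elliptic regularity, $\mathcal L$ is a bounded functional on the even functions in $L^2_\rho\cap L^3(B_1)$. It is nonzero, since $\mathcal L(1)=-1/\alpha$ in the first case and $\mathcal L(e_\alpha)=1$ in the second. Hence $\mathcal L(F)=\int F{\sf k}\,dz$ for an even function ${\sf k}\neq0$ in $\rho L^2_\rho+L^{3/2}(B_1)$.

Let $E(z)\in\R^N$ be the vector of the values at $z$ of a basis of $\mathcal V$. It is nonzero for $z\neq0$. We claim that
\begin{equation}\label{inj}
z,z'\neq0,\quad E(z')=cE(z)\quad\Longrightarrow\quad z'=\pm z,\quad c=1.
\end{equation}
Indeed, let $b_1,b_2$ be orthonormal and perpendicular to $z$. The polynomial $((b_1+ib_2)\cdot x)^{2j}$ is harmonic and vanishes at $z$, so it vanishes at $z'$. Hence $z'=sz$ for some $s\neq0$, and $c=s^{2j}$. The second summand of $P_*$ then gives
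\[
s^2|z|^2-8j-2=s^2(|z|^2-8j-2).
\]
Thus $s^2=1$, which proves \eqref{inj}.

Let $\nu$ be the image of the finite signed measure $|E|^{7/3}{\sf k}\,dz$ under the map $\hat E=E/|E|$ into $S^{N-1}$. If the lemma is false, then
\begin{equation}\label{cos}
\int f(b\cdot\vartheta)\,d\nu(\vartheta)=0\qquad\text{for all }b\in\R^N.
\end{equation}
Away from $s=0$, the one dimensional Fourier transform of $f$ equals $C\,{\rm sgn}(s)|s|^{-10/3}$. Here $C\neq0$, because $f$ is not a polynomial. So for $\varphi\in C_c^\infty(\R^N\setminus\{0\})$ the Fourier slice formula gives
\[
\int f(b\cdot\vartheta)\hat\varphi(b)\,db=C'\int_0^\infty\big(\varphi(s\vartheta)-\varphi(-s\vartheta)\big)s^{-\frac{10}3}ds,\qquad C'\neq0.
\]
We integrate this against $\nu$, with $\varphi(s\vartheta)=\varphi_1(s)\varphi_2(\vartheta)$. By \eqref{cos}, $\nu$ is invariant under $\vartheta\mapsto-\vartheta$.

By \eqref{inj}, the set $\hat E(\R^5\setminus\{0\})$ which carries $\nu$ is disjoint from its antipodal image. Therefore $\nu=0$. Again by \eqref{inj}, every compact set $B=-B\subset\R^5\setminus\{0\}$ equals $\hat E^{-1}(\hat E(B))$. Hence $\int_B|E|^{7/3}{\sf k}\,dz=0$ for all such $B$. Since ${\sf k}$ is even, ${\sf k}=0$. This is a contradiction.
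\end{proof}

After multiplying $P_*$ by a suitable real constant, we have for small $T$
\begin{equation}\label{Lam}
\Lambda(t):=-c_*\int_t^T\Theta(0,t')\,dt'=(\sqrt A+o(1))\,\sigma^{\alpha+1}\tau^\iota>0.
\end{equation}
Here $\iota=1$ if $3\mid j$ and $\iota=0$ otherwise, and $o(1)$ refers to $\sigma\to0$. Since $2\alpha+2=\frac{14j}3+4$, it remains to find a solution with $v$ bounded and $\sqrt\lambda/\Lambda\to1$.

\subsection{Choice of parameters}
We take $\gamma=\frac1{20(\alpha+1)}$. We choose a small $\delta$, then a large $R$, and finally a small $T\leq\delta^4$. Implicit constants below do not depend on these three numbers. Put
\[
\omega(t)=\delta\sigma^\alpha(\sigma/T)^{\frac14}.
\]
Let $h_1,\cdots,h_N$ be an orthonormal basis of the span of the even eigenfunctions with eigenvalue at most $\alpha$, chosen so that $-A_zh_i=\nu_ih_i$. There is no eigenvalue in $(\alpha,\alpha+\frac14]$.

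With $w$ and $D$ as in \eqref{D}, the unstable coordinates of a solution are
\[
X_i=\frac{(w,h_i)_\rho}\omega\quad(1\leq i\leq N),\qquad X_{N+1}=\frac{\sqrt\delta\,D}{\sigma\omega},\qquad X_{N+2}=\lambda^\gamma{\sf a}.
\]
For ${\bf d}\in[-1,1]^{N+2}$ we take the even initial data $\Q_{\lambda_0}+v_0$, where
\begin{align*}
\sqrt{\lambda_0}&=\Lambda(0)+c_*\sqrt\delta\,T^{\alpha+1}d_{N+1},\\
v_0&=\chi\Big(\frac{|x|}{T^{1/4}}\Big)\Big[T^jP_*+T^\alpha\Big(|\log T|\,\Pi f(P_*)+\chi\Big(\frac{|z|}R\Big)G_*+\delta\sum_{i=1}^Nd_ih_i\Big)\Big]\\
&\qquad+b_1\zeta\Big(\frac x{\lambda_0}\Big)+b_2Y\Big(\frac x{\lambda_0}\Big).
\end{align*}
The bracket is evaluated at $z=x/\sqrt T$. The constants $b_1,b_2$ are determined by the orthogonality in \eqref{dec} and by $X_{N+2}(0)=d_{N+2}$.

The first line of $v_0$ tends to zero uniformly as $T\to0$. Hence $|b_1|+|b_2|\lesssim\lambda_0^{-\gamma}$, and $\xi^\gamma|v_0|\leq C_1$ with $C_1$ independent of $\delta,R,T$. The second line has $H^1_\rho$ norm $O(\lambda_0^{-\gamma}\epsilon^{3/2})=o(T^\alpha)$. For large $R$ and small $T$ we therefore have
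\[
\Big\|w(0)-\omega(0)\sum_{i=1}^Nd_ih_i\Big\|_{H^1_\rho}\leq\frac14\omega(0).
\]
By \eqref{D1} with $m=CT^{-\gamma/2}$, we also have $X_{N+1}(0)=d_{N+1}+O(\sqrt\delta)$. Thus
\begin{equation}\label{X0}
\max_i|X_i(0)-d_i|\leq\tfrac14.
\end{equation}

Put $M_0=2C_0(C_1+2)$. Let $[0,t^*({\bf d}))$ be the maximal subinterval of $[0,T)$ on which the solution and the decomposition \eqref{dec} exist and
\begin{equation}\label{boot}
\sup_x\xi^\gamma|v|<M_0,\qquad|\sqrt\lambda-\Lambda|<\frac\Lambda2,\qquad\|w\|_{H^1_\rho}<\sigma^\alpha,\qquad\max_i|X_i|<2.
\end{equation}
These inequalities hold at $t=0$. As long as $u$ is bounded, it keeps the decay $O(|x|^{-3})$ of its data. Hence all the quantities in \eqref{boot} are continuous in $(t,{\bf d})$.

\subsection{Estimates for $t<t^*$}
\begin{lem}\label{improve}
On $[0,t^*)$ the first three inequalities in \eqref{boot} hold, in the non-strict form, with their right-hand sides halved. Moreover
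\begin{align*}
\frac{dX_i}{d\tau}&=\Big(\alpha+\frac14-\nu_i\Big)X_i+O(\delta)\qquad(1\leq i\leq N),\\
\frac{dX_{N+1}}{d\tau}&=\Big(\alpha+\frac54\Big)X_{N+1}+O(\sqrt\delta),\qquad
\lambda^2\frac{dX_{N+2}}{dt}=\mu_0X_{N+2}+O(\lambda).
\end{align*}
\end{lem}

\begin{proof}
For small $T$ we have $M_0\xi^{-\gamma}\leq\eta(\xi^{-3/2}+T^{-3/4})$. So Proposition \ref{inner} (ii) gives $\xi^\gamma|v|\leq M_0/2$.

From \eqref{boot}, \eqref{Lam} and \eqref{beta},
\begin{equation}\label{crude}
|v|+|\beta|\lesssim\lambda^{-\gamma}\lesssim\sigma^{-\frac1{10}},\qquad\epsilon^{\frac12}\lesssim\sigma^{\alpha+\frac34}\tau.
\end{equation}
By \eqref{out} and \eqref{Theta},
\[
w_\tau=A_zw+\sigma\mathcal R+\sigma\big(f(v)-f(P)\big).
\]
The bound in \eqref{out} gives $\sigma\|\mathcal R\|_\rho\lesssim\epsilon^{1/2}\sigma^{-1/10}\lesssim\sigma^{\alpha+1/2}$. For the last term, we have
\begin{equation}\label{fdiff}
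|f(v)-f(P)|\lesssim\sigma^{-\frac2{15}}|v-P|\quad\text{for }|x|\leq1,\qquad\|v-P\|_{H^1_\rho}\lesssim\sigma^\alpha\tau.
\end{equation}
The region $|x|\geq1$ contributes less than any power of $\sigma$ in $L^2_\rho$. Therefore
\[
\|w_\tau-A_zw\|_\rho\lesssim\sigma^{\alpha+\frac12}\leq\delta^{-1}\sqrt T\,\omega\leq\delta\omega.
\]
This proves the equations for $X_1,\cdots,X_N$. Lemma \ref{heat} (ii) with $a=\alpha+\frac14$, together with $|X_i|<2$, gives $\|w\|_{H^1_\rho}\lesssim\omega$. This is at most $\frac12\sigma^\alpha$ for small $\delta$.

The condition \eqref{m} holds with $r=\sqrt\sigma$ and $m=C\sigma^{-\gamma/2}$. By \eqref{crude} and \eqref{fdiff},
\[
m\epsilon^{\frac12}+\int|f(v)-f(P)|\,\Gamma\,dx\lesssim\sigma^{\alpha+\frac12}\leq\omega.
\]
So \eqref{D1} and \eqref{D2} give
\[
|\sqrt\lambda-\Lambda-c_*D|\lesssim\sigma\omega,\qquad|D'|\lesssim\omega.
\]
This proves the equation for $X_{N+1}$. It also shows that
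\begin{equation}\label{final}
|\sqrt\lambda-\Lambda|\lesssim\sqrt\delta\,\sigma^{\alpha+1}(\sigma/T)^{\frac14},
\end{equation}
which is at most $\Lambda/4$ for small $\delta$.

Finally we test \eqref{in} with $Y$. Since $(Z,Y)_2=0$, \eqref{N} and \eqref{crude} give $\lambda^2{\sf a}'=\mu_0{\sf a}+O(\lambda^{3/2-2\gamma})$. Together with $|\lambda\lambda'|\lesssim\lambda^{3/2-\gamma}$, this proves the equation for $X_{N+2}$.
\end{proof}

\subsection{Conclusion}
By Lemma \ref{improve}, $X_i\frac{dX_i}{dt}>0$ whenever $|X_i|\geq\frac12$. Suppose that $t^*({\bf d})<T$ for every ${\bf d}$. On $[0,t^*)$ the solution is bounded and $\lambda^{3/2}\|v\|_\infty$ is small. So the solution and the decomposition continue beyond $t^*$. By Lemma \ref{improve}, the only inequality of \eqref{boot} which can fail at $t^*$ is the last one. Thus $\max_i|X_i(t^*)|=2$.

The exit is transversal, so $t^*$ is continuous in ${\bf d}$. Hence ${\bf d}\mapsto X(t^*({\bf d}))$ is a continuous map without zeros. On the face $d_i=\pm1$ we have $\pm X_i(0)\geq\frac34$ by \eqref{X0}, and therefore $\pm X_i(t^*)>0$. This contradicts the Poincar\'e--Miranda theorem.

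Hence $t^*({\bf d})=T$ for some ${\bf d}$. For this solution, \eqref{Lam} and \eqref{final} give the asserted behavior of $\lambda(t)$.

It remains to show that $v$ is bounded for $t\geq\frac T2$. We have $\|v\|_\rho\lesssim\sigma^j$. Proposition \ref{inner} (i) with $r=\sqrt\sigma$ and $l^2=\sigma/2$ gives
\[
|v|\lesssim\lambda^{-\gamma}\sigma^j\lesssim1\qquad\text{for }|x|\leq\sqrt\sigma.
\]
For $|x|\geq\sqrt\sigma$, \eqref{out} and \eqref{crude} give $|v_t-\Delta v|\lesssim\sigma^{-7/30}$, which is integrable in $t$. By the maximum principle $v$ is bounded there as well. This proves Theorem \ref{Thm2}.\qed

\begin{thebibliography}{99}
\bibitem{Ary} S. Aryan, Soliton resolution for the energy-critical nonlinear heat equation in the radial case, preprint (2024).
\bibitem{BK} H. Brezis, T. Kato, Remarks on the Schr\"odinger operator with singular complex potentials, J. Math. Pures Appl. 58 (1979).
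\bibitem{CMR} C. Collot, F. Merle, P. Rapha\"el, Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions, Comm. Math. Phys. 352 (2017).
\bibitem{DdPW} J. D\'avila, M. del Pino, J. Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, Invent. Math. 219 (2020).
\bibitem{dPMW} M. del Pino, M. Musso, J. Wei, Type II blow-up in the 5-dimensional energy critical heat equation, Acta Math. Sin. (Engl. Ser.) 35 (2019).
\bibitem{dPMWZZ} M. del Pino, M. Musso, J. Wei, Q. Zhang, Y. Zhou, Type II finite time blow-up for the three dimensional energy critical heat equation, arXiv:2002.05765.
\bibitem{DM} T. Duyckaerts, F. Merle, Dynamics of threshold solutions for energy-critical wave equation, Int. Math. Res. Pap. (2008).
\bibitem{FHV} S. Filippas, M. A. Herrero, J. J. L. Vel\'azquez, Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity, Proc. R. Soc. Lond. A 456 (2000).
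\bibitem{GK1} Y. Giga, R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, Comm. Pure Appl. Math. 38 (1985).
\bibitem{GK2} Y. Giga, R. V. Kohn, Characterizing blowup using similarity variables, Indiana Univ. Math. J. 36 (1987).
\bibitem{GMS} Y. Giga, S. Matsui, S. Sasayama, Blow up rate for semilinear heat equations with subcritical nonlinearity, Indiana Univ. Math. J. 53 (2004).
\bibitem{Har5} J. Harada, A higher speed type II blowup for the five dimensional energy critical heat equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020), arXiv:1906.03976.
\bibitem{Har6} J. Harada, A type II blowup for the six dimensional energy critical heat equation, Ann. PDE 6 (2020).
\bibitem{HV1} M. A. Herrero, J. J. L. Vel\'azquez, Blow-up behaviour of one-dimensional semilinear parabolic equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).
\bibitem{HV2} M. A. Herrero, J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, C. R. Acad. Sci. Paris 319 (1994).
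\bibitem{JK} U. Jeong, T. Kim, Classification for the 2-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension 6, arXiv:2609.27683.
\bibitem{KM} K. Kim, F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation, arXiv:2404.04247.
\bibitem{Kim} T. Kim, No bubble trees for the 1-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions, arXiv:2608.22447.
\bibitem{Kol} A. Koldobsky, Fourier Analysis in Convex Geometry, Amer. Math. Soc., 2005.
\bibitem{LSW} T. Li, L. Sun, S. Wang, A slow blow up solution for the four dimensional energy critical semi linear heat equation, arXiv:2204.11201.
\bibitem{MM} H. Matano, F. Merle, On nonexistence of type II blowup for a supercritical nonlinear heat equation, Comm. Pure Appl. Math. 57 (2004).
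\bibitem{Miz} N. Mizoguchi, Rate of type II blowup for a semilinear heat equation, Math. Ann. 339 (2007).
\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, Duke Math. J. 139 (2007).
\bibitem{Poon} C.-C. Poon, Unique continuation for parabolic equations, Comm. Partial Differential Equations 21 (1996).
\bibitem{QS} P. Quittner, Ph. Souplet, Superlinear Parabolic Problems, Birkh\"auser, 2007.
\bibitem{Sch} R. Schweyer, Type II blow-up for the four dimensional energy critical semi linear heat equation, J. Funct. Anal. 263 (2012).
\bibitem{WW} K. Wang, J. Wei, Refined blowup analysis and nonexistence of type II blowups for an energy critical nonlinear heat equation, preprint (2021).
\bibitem{WYZZ} J. Wei, Z. Ye, X. Zeng, Q. Zhang, Co-existence of type II blow-ups with multiple blow-up rates for five-dimensional heat equation with critical nonlinear boundary conditions, arXiv:2404.11134.
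\bibitem{ZZ} L. Zhang, J. Zhao, Construction of blow-up solution for 5 dimensional critical Fujita type equation with different blow-up speed, arXiv:2008.03890.
\end{thebibliography}

\end{document}
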